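\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On sections of vector bundles with non-hyperbolic zero locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the sections of a highly twisted vector bundle on a projective variety whose zero locus contains entire curves. We show that if these curves impose $h$ conditions on forms whose degree is the twist, then the section lies in a Zariski closed set of codimension proportional to $h$. This determines, for every $c$, the largest components of the closure of the locus where the entire curves fill out dimension at least $c$. We deduce that hyperbolicity is Zariski open and Lang's hyperbolicity conjecture holds outside a set of codimension quadratic in the twist. We also find the exact codimension of the complete intersections of high twist whose cotangent sheaf is not ample.
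\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be an integral complex projective variety, $V$ a globally generated vector bundle on $X$, and $Z(s)$ the zero scheme of a section $s\in H^0(V(N))$. An entire curve is a nonconstant holomorphic map from $\CC$. The \emph{exceptional set} $\Exc(Z(s))$ is the Zariski closure of the union of the entire curves in $Z(s)$. By Brody's theorem \cite{Brody}, it is empty exactly when $Z(s)$ is Kobayashi hyperbolic. Kobayashi's conjecture, proved by Siu \cite{Siu} and Brotbek \cite{Brotbek}, says that this is the case for a general hypersurface of large degree. We are concerned with the sections that are not general.

\begin{problem}\label{Q}
How large is the Zariski closure of the set of $s$ for which $Z(s)$ is not hyperbolic, or for which $\Exc(Z(s))$ has a given size? What are its components?
\end{problem}

Tseng \cite{Tseng} treated the corresponding problem for sections whose zero locus has excess dimension. He showed that, for large $N$, the largest components consist of sections vanishing on subvarieties of the lowest possible degree. When $\rank(V)\geq\dim(X)$, an entire curve in $Z(s)$ forces excess dimension, so his theorem applies to Problem \ref{Q}. In smaller rank there need be no excess intersection, and entire curves have no Hilbert scheme to which a dimension count could be applied. We show that the answer nevertheless has the same form in every rank.

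Write $h_\Sigma$ for the Hilbert function of a closed subset $\Sigma\subset X$. Our main result is the following.

\begin{theorem}\label{MAIN}
There are constants $C$ and $N_0$, depending only on $(X,\OO_X(1),V)$, such that for all $N\geq N_0$ and all $h>0$, the Zariski closure of
\[
\{s\in H^0(V(N))\mid h_{\Exc(Z(s))}(N)\geq h\}
\]
has codimension at least $h/C$.
\end{theorem}

Neither $X$ nor $Z(s)$ is assumed to be smooth. The case $h=1$ contains Kobayashi's conjecture in large degree, which we do not use in the proof. The dependence on $h$ is optimal up to the constant, because containing a fixed subvariety $Y$ costs about $\rank(V)h_Y(N)$ conditions. Since $C$ is independent of $N$, the estimate also leads to exact answers.

\begin{theorem}\label{DIM}
Let $c\geq1$, and suppose $X$ has a $c$-dimensional subvariety $Y$ with $\Exc(Y)=Y$. For large $N$, each largest component of the Zariski closure of $\{s\mid\dim\Exc(Z(s))\geq c\}$ has a dense set of members that vanish on such a $Y$ of least possible degree.
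\end{theorem}

Theorem \ref{COMP} also gives the next largest components, and the codimension of each. Further consequences are stated in Section \ref{statements}. For instance, outside a closed set of codimension at least a constant times $N^2$, the only obstructions to hyperbolicity are rational and elliptic curves of degree at most $N$.

\subsection{Special case: hypersurfaces and complete intersections in projective space}
\begin{corollary}\label{HYP}
Let $1\leq c\leq n-1$ and let $d$ be large in terms of $n$. The Zariski closure of the set of degree $d$ hypersurfaces in $\PP^n$ whose exceptional set has dimension at least $c$ has codimension exactly
\[
\binom{d+c}{c}-(c+1)(n-c).
\]
Its unique largest component consists of the hypersurfaces containing a $c$-plane. Its unique second largest component is the closure of the set of hypersurfaces containing an integral quadric of dimension $c$.
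\end{corollary}

For $c=1$, these two components have codimensions $d-2n+3$ and $2d-3n+2$. Thus every member of a general linear system of dimension $d-2n+2$ is hyperbolic, and no complete subvariety of $|\OO(d)|$ of larger dimension has this property. Some lower bound on $d$ is needed: every quartic surface contains a rational curve, while those containing a line form a divisor.

The core of the argument is algebraic, and it applies equally to Debarre's conjecture on cotangent bundles.

\begin{corollary}\label{COT}
Work over an algebraically closed field of any characteristic. Fix $d_1,\ldots,d_r\geq0$ with $n/2\leq r\leq n-1$. For large $N$, the tuples $s$ of forms of degrees $d_i+N$ on $\PP^n$ for which $\Omega_{Z(s)}$ is not ample form a closed set of codimension exactly $\sum_i(d_i+N+1)-2(n-1)$. Its unique largest component consists of the tuples that vanish on a line.
\end{corollary}

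In the language of Problem \ref{Q}, the theorems of Siu and Brotbek say that the non-hyperbolic hypersurfaces are not Zariski dense. Diverio, Merker and Rousseau \cite{DMR} proved the analogous statement for algebraic degeneracy, and Xie \cite{Xie} and Brotbek and Darondeau \cite{BD} proved it for cotangent bundles. See \cite{Demailly,BK} for effective degrees.

The closest result we know is the recent theorem of Guo, Hou and Xie \cite{GHX}. They show that the non-hyperbolic hypersurfaces in $\PP^n$ have real Hausdorff codimension $2(d-2n+3)$ when $n$ is large and $d\geq 2n-2$, and also when $n\geq8$ and $d$ is large. Hausdorff dimension does not control the Zariski closure. For large $d$, the case $c=1$ of Corollary \ref{HYP} therefore strengthens their formula, extends it to all $n$, and identifies the components. Their range of degrees is optimal, whereas our $N_0$ is large. We do not treat complements of hypersurfaces.

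\subsection{The method}
Our division into low and high degree follows \cite{Tseng}. For high degree, we write an arbitrary section as $s=s_0+\sum\varphi_I\tau^{pI}$, where the $\tau^{pI}$ are high powers of monomials, and we treat the jets of the $\varphi_I$ as new variables. If too many $s$ are exceptional, we obtain a variety of large dimension in these variables on which a certain divisor is not big. The uncontrolled term $s_0$ drops out of the equations of this variety at infinity. This yields an inequality between intersection numbers that forces the divisor to be big.

Several ingredients come from earlier work. Equations of Fermat type, the divisibility of their jets, and the use of a codimension bound for excess intersections \cite{Benoist} are taken from \cite{BD,Brotbek}, and the use of Wronskians from \cite{Brotbek}. In those papers one specializes to the Fermat family, while we translate it through every section. Adding variables so that a small bad locus sweeps out a large one is in the spirit of the Grassmannian technique of Riedl and Yang \cite{RY}; see also \cite{CR}. The decomposition of $s$ resembles Poonen's \cite{Poonen}. For the compactification of jets by punctual subschemes, see \cite{Berczi}.

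\section{Definitions and setup}\label{defs}
Let $K$ be an algebraically closed field. We take $K=\CC$ in every statement that involves entire curves, geometric genus, or varieties of general type. Fix an integral closed subvariety $X\subset\PP^R$ of dimension $n\geq1$ and a globally generated vector bundle $V$ of rank $r\geq 1$ on $X$. Subvarieties are integral and closed, and closures are Zariski closures. The empty set has infinite codimension. The main symbols are collected in Table \ref{symbols}.

\subsection{Hilbert schemes and Hilbert functions}
For a closed subset $\Sigma\subset\PP^R$, let $h_\Sigma(k)$ be the dimension of the space of forms of degree $k$ modulo those vanishing on $\Sigma$.

\begin{definition}\label{defD}
For $c\geq1$, let $\mc{G}_{c,e}$ be the reduced open locus in $\Hilb(X)$ of subvarieties of dimension $c$ and degree at most $e$. For an irreducible closed subset $\mc{C}\subset\mc{G}_{c,e}$, let $\deg\mc{C}$ be the degree of its members $Y$, and put $P_{\mc{C}}(t)=\chi(V(t)|_Y)$. Let $D(\mc{C},N)\subset H^0(V(N))$ be the closure of the set of sections vanishing on some member of $\mc{C}$.
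\end{definition}

The scheme $\mc{G}_{c,e}$ is of finite type by Chow's finiteness theorem; see \cite[Section 2.2]{Tseng}. The leading term of $P_{\mc{C}}$ is $r\deg(\mc{C})t^c/c!$.

\begin{definition}\label{defE}
A subvariety $Y$ is \emph{exceptional} if $\Exc(Y)=Y$. An \emph{exceptional family} of dimension $c$ subvarieties is an irreducible component of the closure of the set of exceptional members of $\mc{G}_{c,e}$, for some $e$. Let $E_c(N)$ be the closure of
\[
\{s\in H^0(V(N))\mid\dim\Exc(Z(s))\geq c\}.
\]
\end{definition}

If a closed set is the closure of a union of irreducible subsets, then each of its components is the closure of the union of those subsets that it contains. In particular, every component of an exceptional set is exceptional. A curve is exceptional exactly when its geometric genus is at most one.

\subsection{Jets and slow curves}\label{jets}
Fix an integer $\ell\geq2$ with $r\ell\geq n$. Let $J\subset X\times\Hilb^\ell(X)$ be the reduced closed subscheme of pairs $(x,\gamma)$, where $\gamma$ has length $\ell$ and support $\{x\}$. We write $\gamma$ for the pair, and put $\pi(\gamma)=x$ and $b=\dim J\geq n$.

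A vector bundle $F$ on $X$ gives a vector bundle $F^{[\ell]}$ on $J$ with fibers $H^0(F|_\gamma)$. Forms of degree at least $\ell-1$ restrict onto the functions on $\gamma$, so
\begin{equation}\label{onto}
H^0(V(k))\to H^0(V(k)|_\gamma)\quad\text{is surjective for }k\geq\ell-1.
\end{equation}
Writing line bundles additively, set
\[
H=\pi^*\OO(1),\qquad A=H+\det\OO(\ell)^{[\ell]}.
\]
The Hilbert scheme embeds in the Grassmannian of rank $\ell$ quotients of the space of forms of degree $\ell$ \cite{Gotzmann}. Hence $A$ is very ample.

\begin{definition}\label{defslow}
Fix a rational number $\eta>0$. For $s\in H^0(V(N))$, let $J(s)=\{\gamma\in J\mid s|_\gamma=0\}$. An integral closed curve $\Gamma\subset J(s)$ is \emph{slow} if
\[
A\cdot\Gamma\leq\eta N\,(H\cdot\Gamma).
\]
Let $\Sigma(s)\subset Z(s)$ be the closure of the union of the images $\pi(\Gamma)$ of all slow curves.
\end{definition}

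A slow curve has $H\cdot\Gamma>0$, so $\Sigma(s)$ has no isolated points.

\section{Statement of Results}\label{statements}
Everything follows from an algebraic theorem about $\Sigma(s)$, which holds in any characteristic.

\begin{theorem}\label{SLOW}
There are $\eta>0$, $C$ and $N_0$, depending only on $X\subset\PP^R$, $V$ and $\ell$, with the following properties.
\begin{enumerate}
\item For $N\geq N_0$ and $h>0$, the closure of $\{s\mid h_{\Sigma(s)}(N)\geq h\}$ has codimension at least $h/C$ in $H^0(V(N))$.
\item Let $Y\subset X$ be a closed subscheme, and let $N$ be large in terms of $Y$. For every $s_1\in H^0(V(N))$, a general $s\in s_1+H^0(I_Y\otimes V(N))$ has $\Sigma(s)\subset Y$.
\end{enumerate}
\end{theorem}

The next proposition explains what $\Sigma(s)$ detects. We call a coherent sheaf ample if $\OO(1)$ is ample on the Proj of its symmetric algebra.

\begin{proposition}\label{DETECT}
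Suppose $\eta N\geq2(\ell^2+2)$. If $K=\CC$, then $\Sigma(s)$ contains
\begin{enumerate}
\item every entire curve in $Z(s)$;
\item every positive dimensional subvariety of $Z(s)$ that is not of general type;
\item every integral curve in $Z(s)$ whose geometric genus $g$ and degree $e$ satisfy $2g-2\leq\eta Ne/\ell^2$.
\end{enumerate}
If $\ell=2$ and $K$ is arbitrary, then $\Omega_{Z(s)}$ is ample if and only if its restriction to $\Sigma(s)$ is ample.
\end{proposition}

Theorem \ref{MAIN} is immediate from Theorem \ref{SLOW}(1) and Proposition \ref{DETECT}(1). Here is the precise form of Theorem \ref{DIM}.

\begin{theorem}\label{COMP}
Fix $c,e\geq1$, and let $\mc{C}$ range over the finitely many exceptional families of subvarieties of dimension $c$ and degree at most $e$. The following hold for large $N$.
\begin{enumerate}
\item $D(\mc{C},N)$ is an irreducible subset of $E_c(N)$, of codimension $P_{\mc{C}}(N)-\dim\mc{C}$ in $H^0(V(N))$.
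\item An inclusion $D(\mc{C},N)\subset D(\mc{C}',N)$ forces $\deg\mc{C}=\deg\mc{C}'$.
\item The components of $E_c(N)$ of codimension at most $(e+\frac12)rN^c/c!$ are exactly those $D(\mc{C},N)$ that are maximal under inclusion.
\end{enumerate}
\end{theorem}

If $X$ has no exceptional subvariety of dimension $c$, this says that the codimension of $E_c(N)$ grows faster than $N^c$.

\subsection{The conjectures of Lang and Green--Griffiths}
Lang \cite{Lang} conjectured that a projective variety is hyperbolic if and only if all its subvarieties are of general type. It is also expected that hyperbolicity is Zariski open, and that it is equivalent to algebraic hyperbolicity; see \cite{Demailly}. The latter means that $2g-2\geq\epsilon e$ for a fixed $\epsilon>0$ and all integral curves of geometric genus $g$ and degree $e$.

\begin{theorem}\label{LANG}
For large $N$, there is a closed set of codimension at least $N^2/(2C)$ in $H^0(V(N))$ outside which the following are equivalent:
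\begin{enumerate}
\item $Z(s)$ is hyperbolic;
\item every positive dimensional subvariety of $Z(s)$ is of general type;
\item $Z(s)$ is algebraically hyperbolic;
\item $Z(s)$ contains no curve of geometric genus at most $1$ and degree at most $N$.
\end{enumerate}
Outside this set, hyperbolicity is a Zariski open condition, and $\Exc(Z(s))$ is a union of rational and elliptic curves of total degree at most $N$.
\end{theorem}

Algebraic degeneracy holds outside a set of codimension at least a constant times $N^{n-r+1}$. By \cite{Tseng}, this is the order of the codimension of the sections whose zero locus has the wrong dimension.

\begin{corollary}\label{GGL}
Suppose $r<n$ and $N$ is large. Outside a closed set of codimension at least $N^{n-r+1}/(C\,(n-r+1)!)$, every $Z(s)$ that is integral of dimension $n-r$ satisfies $\Exc(Z(s))\neq Z(s)$.
\end{corollary}

In the other direction, the exceptional set of any projective manifold already occurs as that of a smooth hypersurface.

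\begin{corollary}\label{EMB}
Every complex projective manifold $Y$ of dimension $k\geq1$ embeds in a smooth hypersurface of $\PP^{2k+1}$ all of whose entire curves lie in $Y$. In particular, every hyperbolic projective manifold embeds in a smooth hyperbolic hypersurface.
\end{corollary}

\section{Proofs}
\subsection{Case of low degree}
Subvarieties of bounded degree are handled by an incidence correspondence, as in \cite[Section 4.1]{Tseng}.

\begin{proposition}\label{LOW}
Let $\mc{C},\mc{C}'\subset\mc{G}_{c,e}$ be irreducible closed subsets, and let $N$ be large. Then
\[
\wt{D}=\{(s,Y)\in H^0(V(N))\times\mc{C}\mid s|_Y=0\}
\]
is a vector bundle over $\mc{C}$, and $D(\mc{C},N)$ is irreducible of codimension $P_{\mc{C}}(N)-\dim\mc{C}$. If $D(\mc{C},N)\subset D(\mc{C}',N)$, then $\deg\mc{C}=\deg\mc{C}'$.
\end{proposition}

\begin{proof}
By Serre vanishing in a family of finite type, for large $N$ the map $H^0(V(N))\to H^0(V(N)|_Y)$ is onto a space of dimension $P_{\mc{C}}(N)$ for all $Y\in\mc{C}$. The kernels form the vector bundle $\wt{D}$, and
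\[
\dim\wt{D}=h^0(V(N))-P_{\mc{C}}(N)+\dim\mc{C}.
\]

Let $Y\in\mc{C}$ and $Y'\in\mc{G}_{c,e}$ be distinct. Choose $v_1,\ldots,v_r\in H^0(V)$ that form a basis at the generic points of $Y$ and $Y'$. For forms $G_i$ of degree $N$, the section $\sum G_iv_i$ vanishes on $Y\cup Y'$ only if every $G_i$ does. So vanishing on $Y\cup Y'$ imposes at least $rh_{Y\cup Y'}(N)$ conditions. By Lemma \ref{HF1}, the triples $(s,Y,Y')$ with $Y\neq Y'$ and $s$ vanishing on both have dimension at most
\[
h^0(V(N))-r(\deg\mc{C}+1)N^c/c!+O(N^{c-1}).
\]
This is less than $\dim\wt{D}$ for large $N$. Hence, for general $(s,Y)\in\wt{D}$, the only member of $\mc{G}_{c,e}$ on which $s$ vanishes is $Y$. In particular, $\dim D(\mc{C},N)=\dim\wt{D}$.

Suppose $D(\mc{C},N)\subset D(\mc{C}',N)$. Comparing dimensions gives $\deg\mc{C}'\leq\deg\mc{C}$. By properness of the Hilbert scheme, the general $s$ above vanishes on a flat limit of members of $\mc{C}'$. It therefore vanishes on a $c$-dimensional subvariety of degree at most $\deg\mc{C}'$. That subvariety must be $Y$, so the degrees agree.
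\end{proof}

\subsection{Case of high degree}\label{high}
In this subsection we make no assumption on the dimension or degree of $\Sigma(s)$.

\subsubsection{Auxiliary variables}
Choose linear forms $\tau_0,\ldots,\tau_n$ with no common zero on $X$. Put
\[
\mc{I}=\{I\in\mathbb{Z}_{\geq0}^{n+1}\mid I_0+\cdots+I_n=b\},\qquad \rho=r\ell\,|\mc{I}|\geq b+1.
\]
For $k\geq2\ell$, set $F_k=V(k)^{[\ell]}\otimes\OO((2\ell-k)H)$. By Lemma \ref{TAUT}, this bundle is globally generated, and the numerical class $\Delta$ of $\det F_k$ does not depend on $k$. It follows that $F_k^\vee\otimes\det F_k\cong\bigwedge^{r\ell-1}F_k$ is globally generated too.

Choose an integer $C_0\geq0$ with $C_0A-\Delta$ nef, and define
\[
C_1=(\rho+b)\,2^b\,n\,b^{n-1},\qquad \eta=\frac{1}{4b\,C_1(2C_0+7)}.
\]
This is the $\eta$ of Theorem \ref{SLOW}. Given $N$, define integers $m,p,\theta$ by
\[
N=m+bp,\qquad \eta N\leq m<\eta N+b,\qquad \theta=(2C_0+7)m.
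\]
We have $C_1\theta\leq N/(4b)+O(1)$ and $p\geq3N/(4b)-O(1)$. So we may take $N$ large enough that
\begin{equation}\label{param}
m\geq(b+2)\ell,\qquad p-\ell>C_1\theta.
\end{equation}

Let $\mc{E}=(V(m)^{[\ell]})^{\oplus\mc{I}}$, a bundle of rank $\rho$, and let $\mc{P}\to J$ be the bundle of lines in $\OO\oplus\mc{E}$. Write $\zeta=\OO_{\mc{P}}(1)$, and write points of $\mc{P}$ as $(\gamma,[y_*:y])$ with $y=(y_I)_{I\in\mc{I}}$. The divisor $\mc{P}_\infty=\{y_*=0\}$ has class $\zeta$, and its complement is the total space of $\mc{E}$. Put
\[
B=\det F_m+A+(m+b\ell)H,\qquad M=\zeta+2B.
\]
The bundle $B$ is ample on $J$, and $(\OO\oplus\mc{E})^\vee\otimes B$ is globally generated. So $M-B$ is globally generated and relatively ample, and $M$ is ample.

For $s_0\in H^0(V(N))$, we will study the closed subset of $\mc{P}$ defined by
\begin{equation}\label{EQ}
y_*\,s_0|_\gamma+\sum_{I\in\mc{I}}y_I\,\tau^{pI}|_\gamma=0\quad\text{in }H^0(V(N)|_\gamma).
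\end{equation}
Its intersection with $\mc{P}_\infty$ does not depend on $s_0$.

\subsubsection{An estimate at infinity}
\begin{lemma}\label{INF}
Let $Y'\subset\mc{P}_\infty$ be a subvariety of dimension $a-1\geq\rho-1$ on which $\sum_Iy_I\tau^{pI}|_\gamma=0$. Then
\[
(p-\ell)\,H\cdot M^{a-2}\cdot Y'\leq n\,b^{n-1}\,M^{a-1}\cdot Y'.
\]
\end{lemma}

\begin{proof}
Write $x=\pi(\gamma)$. Let $S$ be the set of $i$ for which $\tau_i(x)$ is not identically zero on $Y'$, and let $k=|S|-1\leq n$. The $\tau_i(x)$ with $i\in S$ have no common zero on $Y'$. If $k=0$, then $H$ is trivial on $Y'$ and we are done. Assume $k\geq1$.

Lemma \ref{DIV} gives factorizations $\tau_i^p|_\gamma=\tau_i(x)^{p-\ell}w_i$. Here $w_i$ is a section of $\OO(p)^{[\ell]}\otimes\OO((\ell-p)H)$, and it is invertible on $\gamma$ when $\tau_i(x)\neq0$. In variables $(z_i)_{i\in S}$ on $\PP^k$, consider
\[
Q(z)=\sum_{I\text{ supported in }S}y_I\,w^I\,z^I.
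\]
This is a form of degree $b$ whose coefficients are sections on $Y'$ of
\[
V(N)^{[\ell]}\otimes\OO(\zeta+b(\ell-p)H)=F_N\otimes\OO\bigl(\zeta+(m+b\ell-2\ell)H\bigr).
\]
For $i\notin S$ we have $\tau_i^p|_\gamma=0$ on $Y'$. The hypothesis therefore says that $Q$ vanishes along the graph of the morphism
\[
\psi=[\tau_i(x)^{p-\ell}]_{i\in S}\colon Y'\to\PP^k.
\]

Let $Y^\circ\subset Y'$ be the open set of points at which $Q$ has finitely many zeros in $\PP^k$. We claim it is nonempty. Pick $\gamma$ in the image of $Y'$ with $\tau_i(x)\neq0$ for all $i\in S$. Then $y\mapsto Q$ is a linear surjection from $\mc{E}_\gamma$ onto the space of $r\ell$-tuples of forms of degree $b$ on $\PP^k$. Since $r\ell\geq k$, Lemma \ref{HF3} shows that the $y$ giving infinitely many zeros have codimension at least $b+1$. But the fiber of $Y'$ over $\gamma$ has dimension at least $\rho-1-b$, so it has codimension at most $b$ in $\PP^{\rho-1}$. This proves the claim.

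Let $T$ be the normalization of an integral curve in $Y'$ that meets $Y^\circ$, and let $t_0\in T$ lie over $Y^\circ$. At $t_0$, applying $k$ general linear functionals on the fiber of $F_N$ to $Q$ gives $k$ forms with finitely many common zeros. These functionals extend to global maps $F_N\to\det F_N$. We obtain sections $Q_1,\ldots,Q_k$ of $L+b\lambda$ on $T\times\PP^k$, where $\lambda$ is the hyperplane class of $\PP^k$ and
\[
L=\bigl(\zeta+\det F_N+(m+b\ell-2\ell)H\bigr)|_T.
\]
As $Q_1\neq0$, we have $\deg L\geq0$, so $L+b\lambda$ is nef. The definition of $M$ gives $\deg L\leq M\cdot T$.

The common zero set of the $Q_j$ contains the graph $G$ of $\psi|_T$ and has finite fiber over $t_0$. So $G$ is one of its irreducible components. Put $G_0=T\times\PP^k$, and let $G_j$ be a component of $G_{j-1}\cap\{Q_j=0\}$ containing $G$. Then $G_k=G$, so the dimension drops by exactly one at each step, and $G_j$ occurs in the divisor of $Q_j$ on $G_{j-1}$. By nefness,
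\[
(p-\ell)\,H\cdot T=\lambda\cdot G\leq\lambda\cdot(L+b\lambda)^k=k\,b^{k-1}\deg L\leq n\,b^{n-1}\,M\cdot T.
\]
Finally, cut $Y'$ by $a-2$ general members of a very ample multiple of $M$. Every component of the resulting curve meets $Y^\circ$. Summing the last inequality over these components, with multiplicities, proves the lemma.
\end{proof}

\begin{proposition}\label{NUM}
Let $s_0\in H^0(V(N))$ be arbitrary. Let $Y\subset\mc{P}$ be a subvariety of dimension $a\geq\rho$ that satisfies \eqref{EQ} and is not contained in $\mc{P}_\infty$. Then
\[
M^a\cdot Y>a\,\theta\,H\cdot M^{a-1}\cdot Y.
\]
\end{proposition}

\begin{proof}
Let $Y_\infty=\mc{P}_\infty\cdot Y$. This is an effective cycle, and Lemma \ref{INF} applies to each of its components. Since $H$ and $B$ come from $J$, the class $H\cdot B^i$ is numerically zero for $i\geq b$, and in particular for $i=a-1$. We now use
\[
M^{a-1}-(2B)^{a-1}=\zeta\cdot\sum_{i=0}^{a-2}M^{a-2-i}(2B)^i
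\]
and the nefness of $H$, $B$ and $M-B$ to get
\[
H\cdot M^{a-1}\cdot Y=\sum_{i=0}^{b-1}2^i\,H\cdot M^{a-2-i}\cdot B^i\cdot Y_\infty\leq2^b\,H\cdot M^{a-2}\cdot Y_\infty.
\]
Also $M^{a-1}\cdot Y_\infty=M^{a-1}\cdot(M-2B)\cdot Y\leq M^a\cdot Y$. So Lemma \ref{INF} gives
\[
(p-\ell)\,H\cdot M^{a-1}\cdot Y\leq2^b\,n\,b^{n-1}\,M^a\cdot Y.
\]
The result follows from \eqref{param}, since $a\leq\rho+b$ and $M^a\cdot Y>0$.
\end{proof}

Call an integral closed curve $\wt\Gamma\subset\mc{P}$ \emph{negative} if it is disjoint from $\mc{P}_\infty$ and $(M-\theta H)\cdot\wt\Gamma<0$.

\begin{corollary}\label{FAM}
Let $\mc{Y}\subset H^0(V(N))\times\mc{P}$ be a subvariety satisfying \eqref{EQ}, with $s_0$ the first coordinate, and let $W$ be its image in $H^0(V(N))$. Suppose that the curves $\{s_0\}\times\wt\Gamma\subset\mc{Y}$ with $\wt\Gamma$ negative have dense union in $\mc{Y}$. Then the generic fiber of $\mc{Y}\to W$ has dimension at most $\rho-1$.
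\end{corollary}

\begin{proof}
Suppose the generic fiber $Y$, an integral scheme over $K(W)$, has dimension $a\geq\rho$. The components of a general closed fiber have dimension $a$ and are not contained in $\mc{P}_\infty$. By Proposition \ref{NUM} and generic flatness, $M^a\cdot Y>a\theta\,H\cdot M^{a-1}\cdot Y$.

We now apply Siu's argument \cite[Theorem 2.2.15]{Laz}. Let $G\subset Y$ be the divisor of a nonzero section of $H$. For $j\geq0$, global generation of $H$ gives
\[
h^0(Y,kM-jH)-h^0(Y,kM-(j+1)H)\leq h^0(G,kM-jH)\leq h^0(G,kM).
\]
Summing over $0\leq j<k\theta$, we find
\[
h^0(Y,k(M-\theta H))\geq\frac{k^a}{a!}\,(M^a-a\theta\,H\cdot M^{a-1})\cdot Y-O(k^{a-1}).
\]
So $k(M-\theta H)$ has a nonzero section on $Y$ for some $k>0$. It extends to the part of $\mc{Y}$ over a dense open subset of $W$. The extension vanishes on every negative curve over that subset, contradicting density.
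\end{proof}

\subsubsection{The dimension count}
Let $U\subset H^0(V(m))$ be a subspace and $\Phi=U^{\oplus\mc{I}}$. Define
\[
\mu\colon\Phi\to H^0(V(N)),\qquad\mu(\varphi)=\sum_I\varphi_I\tau^{pI}.
\]
Call $\gamma_1,\ldots,\gamma_q\in J$ \emph{independent} if $U\to\bigoplus_iH^0(V(m)|_{\gamma_i})$ is surjective. This is an open condition on $J^q$.

\begin{proposition}\label{COUNT}
Let $\Lambda\subset H^0(V(N))$ be an affine subspace stable under translation by $\mu(\Phi)$, and let $q\geq1$. Consider the $s\in\Lambda$ for which there are independent $\gamma_1,\ldots,\gamma_q$, each lying on a slow curve in $J(s)$. The closure of this set has codimension at least $q$ in $\Lambda$.
\end{proposition}

\begin{proof}
Take all subsets $\{s\}\times\Gamma_1\times\cdots\times\Gamma_q$ of $\Lambda\times J^q$, where the $\Gamma_i\subset J(s)$ are slow curves whose product contains an independent tuple. Let $\mc{B}$ be a component of the closure of their union. It suffices to show $\dim\mc{B}\leq\dim\Lambda-q$. The subsets contained in $\mc{B}$ have dense union in $\mc{B}$. In particular, the open set $\mc{B}^\circ\subset\mc{B}$ of independent tuples is nonempty.

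Define $\Psi\colon\mc{B}\times\Phi\to\Lambda\times\mc{E}^q\subset\Lambda\times\mc{P}^q$ by
\[
\Psi(s,\gamma_1,\ldots,\gamma_q,\varphi)=\bigl(s-\mu(\varphi),\,(\gamma_1,\varphi|_{\gamma_1}),\ldots,(\gamma_q,\varphi|_{\gamma_q})\bigr).
\]
Let $\mc{Z}$ be the closure of the image, which is irreducible. On a fiber of $\Psi$ in $\mc{B}^\circ\times\Phi$, the $\gamma_i$ are fixed, $\varphi$ satisfies $q\rho$ independent linear equations, and $s$ is determined by $\varphi$. Therefore
\begin{equation}\label{lower}
\dim\mc{Z}\geq\dim\mc{B}+q\rho.
\end{equation}

Let $W\subset\Lambda$ be the projection of $\mc{Z}$, and let $\mc{Y}_i\subset\Lambda\times\mc{P}$ be its projection using the $i$th copy of $\mc{P}$. Since $s|_{\gamma_i}=0$ on $\mc{B}$, the subvariety $\mc{Y}_i$ satisfies \eqref{EQ}. It contains a dense union of curves $\{s-\mu(\varphi)\}\times\wt\Gamma$, where $\wt\Gamma$ is the image of a slow curve $\Gamma$ under the section $\gamma\mapsto\varphi|_\gamma$ of $\mc{E}$. Such a curve is disjoint from $\mc{P}_\infty$. Using $A\cdot\Gamma\leq m\,H\cdot\Gamma$ and $b\ell\leq m$, we get
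\[
M\cdot\wt\Gamma=2B\cdot\Gamma\leq2(C_0+1)\,A\cdot\Gamma+4m\,H\cdot\Gamma\leq(2C_0+6)\,m\,H\cdot\Gamma<\theta\,H\cdot\wt\Gamma.
\]
So $\wt\Gamma$ is negative. By Corollary \ref{FAM}, the generic fiber of each $\mc{Y}_i\to W$ has dimension at most $\rho-1$. The generic fiber of $\mc{Z}\to W$ lies in their product, so
\[
\dim\mc{Z}\leq\dim\Lambda+q(\rho-1).
\]
Comparing with \eqref{lower} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SLOW}]
For (1), take $U=H^0(V(m))$ and $\Lambda=H^0(V(N))$. Put $m'=\lfloor m/\ell\rfloor-1$. Fix an integer $u$ with $N\leq um'$ for all large $N$, and let $C=u^R$. If $h_{\Sigma(s)}(N)\geq h$, then Lemma \ref{HF2} gives $h_{\Sigma(s)}(m')\geq q:=\lceil h/C\rceil$.

The images of the slow curves are dense in $\Sigma(s)$. So there are points $\gamma_1,\ldots,\gamma_q$ on slow curves, and forms $G_1,\ldots,G_q$ of degree $m'$, with $G_i(\pi(\gamma_j))\neq0$ exactly when $i=j$. Then $G_i^\ell$ is invertible on $\gamma_i$ and zero on the other $\gamma_j$. Since $m-\ell m'\geq\ell$, it follows from \eqref{onto} that the $\gamma_i$ are independent. Now apply Proposition \ref{COUNT}.

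For (2), take $U=H^0(I_Y\otimes V(m))$ and $\Lambda=s_1+H^0(I_Y\otimes V(N))$. When $N$ is large, $Y$ is cut out by forms of degree $m-\ell$. Then $U$ surjects onto $H^0(V(m)|_\gamma)$ whenever $\pi(\gamma)\notin Y$. Apply Proposition \ref{COUNT} with $q=1$.
\end{proof}

\subsection{From entire curves to slow curves}
In this subsection $t=\ell^2+2$ and $\eta N\geq2t$.

\begin{lemma}\label{BIG}
Let $K=\CC$, and let $\Theta\subset J(s)$ be a positive dimensional subvariety with $\pi(\Theta)\not\subset\Sigma(s)$. Then $A-tH$ is big on $\Theta$.
\end{lemma}

\begin{proof}
By \cite[Theorem 0.2]{BDPP}, a line bundle on a projective manifold is pseudoeffective if it has nonnegative degree on the curves of every covering family. A general member of such a family on a resolution of $\Theta$ maps birationally onto a curve that does not lie over $\Sigma(s)$. That curve is not slow. So the pullback of $A-\eta NH$ is pseudoeffective. The class $A-tH$ is a positive combination of $A-\eta NH$ and $A$, and is therefore big.
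\end{proof}

Let $f$ be a nonconstant holomorphic map from a connected Riemann surface to $Z(s)$. At a point $z$ where $f$ is an immersion, the length $\ell$ subscheme at $z$ maps isomorphically to a point $\wt f(z)\in J(s)$. In the embedding given by $A$, the coordinates of this point are
\begin{equation}\label{wr}
f_j\cdot\operatorname{Wr}(G_1(f),\ldots,G_\ell(f)).
\end{equation}
Here $(f_0,\ldots,f_R)$ is a local lift of $f$, the $G_i$ are monomials of degree $\ell$, and $\operatorname{Wr}$ is the Wronskian. So $\wt f$ extends to a holomorphic map to $J(s)$. We will use the identity $\operatorname{Wr}(gg_1,\ldots,gg_\ell)=g^\ell\operatorname{Wr}(g_1,\ldots,g_\ell)$.

\begin{proof}[Proof of Proposition \ref{DETECT}]
(1) Let $f\colon\CC\to Z(s)$ be an entire curve with characteristic function $T_f$. We use the first main theorem and the lemma on the logarithmic derivative; see \cite{NW}. Take the $f_j$ to be entire without common zero, say with $f_0\not\equiv0$. A nonzero Wronskian in \eqref{wr} equals
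\[
\prod_{i=1}^{\ell}G_i(f)\cdot\det\bigl(g_i^{(j)}/g_i\bigr)_{1\leq i\leq\ell,\ 0\leq j<\ell},\qquad g_i=G_i(f)/f_0^\ell.
\]
The functions \eqref{wr} are entire. By Jensen's formula and the lemma on the logarithmic derivative, the characteristic function of $\wt f$ with respect to $A$ satisfies
\[
T_{\wt f,A}\leq(\ell^2+1+o(1))\,T_f
\]
outside a set of radii of finite measure. Let $\Theta$ be the closure of $\wt f(\CC)$. If $f(\CC)\not\subset\Sigma(s)$, then a positive multiple of $A-tH$ has a nonzero section on $\Theta$, by Lemma \ref{BIG}. The first main theorem gives $T_{\wt f,A}\geq tT_f-O(1)$, a contradiction.

(2) Let $Y\subset Z(s)$ be a positive dimensional subvariety not contained in $\Sigma(s)$, and let $\wt Y$ be a resolution. Let $\Theta\subset J(s)$ be the closure of the set of points $\wt f(0)$, for immersed germs $f\colon(\CC,0)\to Y_{\mathrm{reg}}$. It is irreducible and $\pi(\Theta)=Y$. By Lemma \ref{BIG}, there is a nonzero section $\sigma$ of $k(A-tH)$ on $\Theta$. We take $k$ so large that every section of $kA$ on $\Theta$ is a polynomial of degree $k$ in the coordinates.

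For a linear form $\tau$, write $\sigma\tau^{kt}$ as such a polynomial and substitute \eqref{wr}. The result is a Green--Griffiths jet differential $\omega_\tau$ of positive weight on $\wt Y$, with values in $\OO(k(\ell^2+1))$. The quotients $\omega_\tau/\tau^{kt}$ agree on a dense set of jets. So they glue to a nonzero jet differential with values in $\OO(-k)$. The bundle of jet differentials is filtered by tensor products of symmetric powers of $\Omega_{\wt Y}$; see \cite{Demailly}. Hence some positive tensor power of $\Omega_{\wt Y}$ contains the big line bundle $\OO(k)$. By a theorem of Campana and P\u{a}un \cite[Theorem 7.11]{CP}, a projective manifold with this property is of general type.

(3) Let $f\colon T\to Z(s)$ be the normalization of the curve. The expressions \eqref{wr} are sections of $f^*\OO(\ell^2+1)\otimes K_T^{\otimes\ell(\ell-1)/2}$. Thus $\Gamma=\wt f(T)$ has $H\cdot\Gamma=e$ and
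\[
A\cdot\Gamma\leq(\ell^2+1)e+\tbinom{\ell}{2}(2g-2)\leq\eta Ne.
\]
So $\Gamma$ is slow.

Finally, let $\ell=2$ and let $K$ be arbitrary. Let $\xi=\OO(1)$ on $\PP(\Omega_{Z(s)})=\operatorname{Proj}\operatorname{Sym}\Omega_{Z(s)}$. A rank one quotient of the cotangent space at a point defines a subscheme of length two. This gives a finite bijective morphism $\PP(\Omega_{Z(s)})^{\mathrm{red}}\to J(s)$. The pullback of $\OO(2)^{[2]}$ is an extension of $2H$ by $\xi+2H$, so $A$ pulls back to the ample class $\xi+5H$.

Suppose $\Omega_{Z(s)}|_{\Sigma(s)}$ is ample. Then $\xi-\epsilon H$ is nef over $\Sigma(s)$ for some rational $0<\epsilon\leq1$. A curve not lying over $\Sigma(s)$ is not slow, so $\xi-\epsilon H$ is positive on it, as $\eta N\geq6$. Thus $\xi-\epsilon H$ is nef. The class $\xi$ is a positive combination of this class and $\xi+5H$, so it is ample. The converse is clear.
\end{proof}

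\subsection{Conclusion of the argument}
\begin{proof}[Proof of Theorems \ref{COMP} and \ref{DIM}]
The exceptional members are dense in $\mc{C}$, so their preimage is dense in the vector bundle $\wt D$ of Proposition \ref{LOW}. Hence $D(\mc{C},N)\subset E_c(N)$. That proposition gives the rest of (1), and (2).

Let $W$ be a component of $E_c(N)$ of codimension $\kappa\leq(e+\frac12)rN^c/c!$. Apply Theorem \ref{MAIN} with $h=C(\kappa+1)$. It shows that a dense set of $s\in W$ satisfy both $\dim\Exc(Z(s))\geq c$ and $h_{\Exc(Z(s))}(N)<C(\kappa+1)$. For such an $s$, let $Y$ be a component of $\Exc(Z(s))$ of dimension at least $c$. Then $Y$ is exceptional and $h_Y(N)\leq C'N^c$, with $C'$ independent of $N$, $W$ and $s$. By Lemma \ref{HF1}, there is a constant $e_1$ such that $\dim Y=c$ and $\deg Y\leq e_1$ once $N$ is large.

There are finitely many exceptional families of degree at most $e_1$, and we take $N$ large enough for (1) to hold for all of them. Then $W\subset D(\mc{C},N)\subset E_c(N)$ for one of these families, so $W=D(\mc{C},N)$. The bound on $\kappa$ forces $\deg\mc{C}\leq e$. As $W$ is a component, it is maximal.

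Conversely, a maximal $D(\mc{C},N)$ with $\deg\mc{C}\leq e$ lies in a component of $E_c(N)$ of codimension at most $(e+\frac12)rN^c/c!$. By what we just proved, it equals that component. This proves (3). Theorem \ref{DIM} follows by taking $e$ to be the least degree of an exceptional subvariety of dimension $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{HYP}]
The $c$-dimensional subvarieties of $\PP^n$ of degree $1$ are the $c$-planes. Those of degree $2$ are the integral quadrics in $(c+1)$-planes. Both families are irreducible, and their members are covered by rational curves. Apply Theorem \ref{COMP} with $V=\OO$ and $e=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COT}]
Take $V=\bigoplus\OO(d_i)$ and $\ell=2$. The non-ample locus is closed, since ampleness is open in proper families \cite[Theorem 1.2.17]{Laz}. It contains the tuples vanishing on a line, since the cotangent bundle of that line is then a quotient of $\Omega_{Z(s)}$. These tuples have the stated codimension by Proposition \ref{LOW}.

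Let $W$ be a component of the non-ample locus of codimension at most $\frac32rN$. By Proposition \ref{DETECT} and Theorem \ref{SLOW}(1), a general $s\in W$ has $\Sigma(s)\neq\emptyset$ and $h_{\Sigma(s)}(N)=O(N)$. By Lemma \ref{HF1}, such an $s$ vanishes on an integral curve of degree at most a constant $e_1$. So $W\subset D(\mc{C},N)$ for a component $\mc{C}$ of $\mc{G}_{1,e_1}$. For large $N$, Proposition \ref{LOW} forces $\deg\mc{C}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LANG}]
Apply Theorem \ref{SLOW}(1) with $h=\binom{N+2}{2}$. Outside the resulting closed set, Lemma \ref{HF1} shows that $\Sigma(s)$ is empty or a curve of degree at most $N$. By Proposition \ref{DETECT}, each of (1)--(4) is then equivalent to every component of $\Sigma(s)$ having geometric genus at least two. Moreover, $\Exc(Z(s))$ is the union of the components of genus at most one.

Condition (4) fails exactly when $Z(s)$ contains the image of a nonconstant stable map of genus at most one and degree at most $N$. This is a closed condition on $s$, because the spaces of such maps to $X$ are proper.
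\end{proof}

\begin{proof}[Proof of Corollary \ref{GGL}]
Let $c=n-r$. If $Z(s)$ is integral of dimension $c$, its class is the top Chern class of $V(N)$. Since $V$ is globally generated, $\deg Z(s)\geq N^r\geq N$. By Lemma \ref{HF1},
\[
h_{Z(s)}(N)\geq\binom{N+c+1}{c+1}-1\geq\frac{N^{c+1}}{(c+1)!}.
\]
Apply Theorem \ref{MAIN} with $h=N^{c+1}/(c+1)!$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{EMB}]
Embed $Y$ in $\PP^{2k+1}$. As $2\dim Y<2k+1$, a general hypersurface of large degree containing $Y$ is smooth \cite[Theorem 7]{KA}. Its entire curves lie in $Y$ by Theorem \ref{SLOW}(2) and Proposition \ref{DETECT}(1).
\end{proof}

\appendix
\section{Facts about Hilbert functions}
The facts in this appendix are standard, and we include short proofs.

\begin{lemma}\label{HF1}
If the $c$-dimensional components of a closed set $\Sigma\subset\PP^R$ have total degree at least $e\geq1$, then
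\[
h_\Sigma(k)\geq\sum_{j=0}^{\min(e-1,k)}\binom{k-j+c}{c}.
\]
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ has pure dimension $c<R$. A general projection maps it birationally onto a hypersurface of the same degree in $\PP^{c+1}$. The homogeneous coordinate ring of the hypersurface injects into that of $\Sigma$. The right side is the Hilbert function of a hypersurface of degree $e$.
\end{proof}

\begin{lemma}\label{HF2}
For a closed set $\Sigma\subset\PP^R$, the function $h_\Sigma$ is nondecreasing, and $h_\Sigma(uk)\leq u^Rh_\Sigma(k)$ for all integers $u\geq1$ and $k\geq0$.
\end{lemma}

\begin{proof}
Choose an affine chart meeting every component of $\Sigma$, and a monomial order that refines degree. Then $h_\Sigma(k)$ counts the standard monomials of degree at most $k$ for the ideal of $\Sigma$ in this chart. A divisor of a standard monomial is standard. So the map $(\alpha_i)\mapsto(\lfloor\alpha_i/u\rfloor)$ on exponents sends standard monomials of degree at most $uk$ to standard monomials of degree at most $k$. Its fibers have at most $u^R$ elements.
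\end{proof}

The next bound is a weak form of those in \cite{Benoist,Tseng}.

\begin{lemma}\label{HF3}
Let $j\geq k\geq1$. Among $j$-tuples of forms of degree $b\geq1$ on $\PP^k$, those with infinitely many common zeros have codimension at least $b+1$.
\end{lemma}

\begin{proof}
For such a tuple, there is $i\leq k$ such that the first $i-1$ forms intersect in codimension $i-1$ and the $i$th vanishes on a component of their intersection. Once the first $i-1$ forms are fixed, there are finitely many such components, all of positive dimension. By Lemma \ref{HF1}, each imposes at least $b+1$ conditions on the $i$th form.
\end{proof}

\section{Facts about tautological bundles}
\begin{lemma}\label{DIV}
For a linear form $\tau$ and $k\geq\ell$, there is a section $w_{\tau,k}$ of $\OO(k)^{[\ell]}\otimes\OO((\ell-k)H)$ on $J$ such that
\[
\tau^k|_\gamma=\tau(x)^{k-\ell}\,w_{\tau,k}(\gamma),\qquad x=\pi(\gamma).
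\]
It is invertible on $\gamma$ if $\tau(x)\neq0$.
\end{lemma}

\begin{proof}
Trivialize $\OO(1)$ locally and write $\tau|_\gamma=\tau(x)+\nu$, so that $\nu^\ell=0$. The expression
\[
\sum_{j=0}^{\ell-1}\binom{k}{j}\tau(x)^{\ell-j}\nu^j
\]
defines a local section with the required property. Its value at a closed point is $\tau^k|_\gamma/\tau(x)^{k-\ell}$ if $\tau(x)\neq0$, and zero otherwise. These values do not depend on the trivialization. Since $J$ is reduced, the local sections glue.
\end{proof}

\begin{lemma}\label{TAUT}
For $k\geq2\ell$, the bundle $F_k=V(k)^{[\ell]}\otimes\OO((2\ell-k)H)$ is globally generated, and the numerical class of $\det F_k$ is independent of $k$.
\end{lemma}

\begin{proof}
By Lemma \ref{DIV} and \eqref{onto}, the sections $w_{\tau,k-\ell}\cdot v|_\gamma$ with $v\in H^0(V(\ell))$ generate $F_k$.

Let $T\to J$ be a map from a smooth projective curve, and let $x\colon T\to X$ be its composition with $\pi$. The pulled back family of subschemes is given by a locally free $\OO_T$-algebra $\mc{A}$ of rank $\ell$. The section $x$ defines a nilpotent ideal $\mathfrak{m}\subset\mc{A}$ with quotient $\OO_T$. For a vector bundle $F$ on $X$, the powers of $\mathfrak{m}$ filter the pullback of $F^{[\ell]}$, with graded pieces $(\mathfrak{m}^j/\mathfrak{m}^{j+1})\otimes x^*F$. Hence
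\[
\deg_TF^{[\ell]}=\rank(F)\deg\mc{A}+\ell\deg x^*F.
\]
For $F=V(k)$, the part that depends on $k$ is $r\ell k\,(H\cdot T)$. The twist in the definition of $F_k$ cancels it.
\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{l|p{9cm}|l}
Symbol & Meaning & Defined in\\\hline
$\mc{G}_{c,e}$ & subvarieties of dimension $c$ and degree at most $e$ & Definition \ref{defD}\\
$D(\mc{C},N)$ & closure of the sections vanishing on a member of $\mc{C}$ & Definition \ref{defD}\\
$E_c(N)$ & closure of the sections with $\dim\Exc(Z(s))\geq c$ & Definition \ref{defE}\\
$J$, $b$ & punctual subschemes of length $\ell$, and $\dim J$ & Section \ref{jets}\\
$H$, $A$ & pullback of $\OO(1)$, and a very ample class on $J$ & Section \ref{jets}\\
$\Sigma(s)$ & closure of the images of the slow curves in $J(s)$ & Definition \ref{defslow}\\
$\mc{E}$, $\rho$ & bundle of auxiliary variables, and its rank & Section \ref{high}\\
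$\mc{P}$, $M$ & compactification of $\mc{E}$, and an ample class on it & Section \ref{high}\\\hline
\end{tabular}
\caption{Notation}\label{symbols}
\end{table}

\end{document}
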